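\documentclass[10pt]{article}

\usepackage{amssymb,amsthm,amsmath,hyperref}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]

\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\dv}{\mathrm{div}\,}
\newcommand{\loc}{\mathrm{loc}}

\allowdisplaybreaks

\begin{document}

\title{Spontaneous current singularities in the 2-D incompressible non-resistive MHD system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
For the 2D viscous and non-resistive MHD system, small perturbations of a uniform magnetic field are known to stay bounded for all time. We prove that magnetic islands destroy such bounds: the electric current becomes unbounded, in finite or infinite time. On $\R^2$ with a uniform background field, this happens for every datum that has islands, all of the same polarity, and the $H^2$ norm then grows at least like a power of time. This covers an open set of smooth data, with no symmetry. On $\R^2$ and on $\T^2$, the current is unbounded for a generic $H^2$ datum whose field has a null point. On $\R^2$ without background field, it is unbounded for a generic datum in each $H^m$, $m\geq2$. The rest state is unstable in all these spaces. The proofs rest on two rigidity properties of magnetostatic equilibria, which show that the initial field has no $H^1$ equilibrium to relax to.

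\textbf{Keywords}: MHD system; current singularity; magnetic relaxation; instability.

\textbf{2020 AMS Subject Classification}: 35Q35, 76W05, 35B40, 35B06.
\end{abstract}

\section{Introduction.}
This paper is about the long-time behavior of strong solutions, of arbitrary size, to the 2D incompressible viscous and non-resistive magnetohydrodynamics (MHD) system
\begin{equation}
\left\{
\begin{array}{l}
\partial_t b+v\cdot\nabla b=b\cdot\nabla v,\ \ (t,x)\in\R^+\times\Omega,\\
\partial_t v+v\cdot\nabla v-\Delta v+\nabla P=b\cdot\nabla b,\\
\dv v=\dv b=0,\\
(v,b)|_{t=0}=(v_0,b_0),
\end{array}
\right.\label{E1.1}
\end{equation}
where $\Omega=\R^2$ or $\Omega=\T^2=\R^2/\mathbb{Z}^2$. The unknowns are the velocity $v$, the magnetic field $b$ and the total pressure $P$. Periodic functions are regarded as functions on $\R^2$. In both cases we can then write
$$
b=(\partial_2\phi,-\partial_1\phi)^\top,\qquad j=\partial_1b_2-\partial_2b_1=-\Delta\phi,
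$$
with the magnetic potential $\phi$ defined on $\R^2$ and the current $j$.

We fix a constant background field $\bar b$, which is the mean of $b_0$ if $\Omega=\T^2$. Let $D^m$ be the space of divergence-free data with $(v_0,b_0-\bar b)\in H^m(\Omega)$. A strong solution on $[0,T^*)$ is one with
$$
(v,b-\bar b)\in C([0,T^*);H^2),\qquad \nabla v\in L^2_{\loc}([0,T^*);H^2).
$$
See \cite{FMRR,Zhang} for the local theory. Such a solution obeys the energy law
\begin{equation}
\|(v,b-\bar b)(t)\|_{L^2}^2+2\int_0^t\|\nabla v\|_{L^2}^2ds=\|(v_0,b_0-\bar b)\|_{L^2}^2.\label{E1.2}
\end{equation}
The flow $X_t$ of $v$ is an area-preserving diffeomorphism of $\R^2$, and the field is frozen in:
\begin{equation}
\phi(t)=\phi_0\circ X_t^{-1}.\label{E1.3}
\end{equation}

Much is known near an equilibrium. For $\bar b\neq0$, Lin, Xu and Zhang \cite{LXZ} proved global existence for small perturbations on $\R^2$. T. Zhang \cite{Zhang} gave an elementary proof, which yields a uniform $H^2$ bound. Decay rates and critical spaces were treated in \cite{RWXZ,HuLin}, and Ding, Pan and Zhu \cite{DPZ} showed that smallness in $H^2$ alone suffices. Sheared and circular background fields were studied in \cite{CHZ,QZ}. Norm inflation is known at borderline regularity \cite{BGG,Wang}. For smooth data far from equilibrium, global regularity is open. The stability of the rest state $(v,b)=(0,0)$ is listed as open in \cite{CL}.

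Physicists expect large fields to behave quite differently from small perturbations. By (\ref{E1.2}) the motion dies out, so the field should relax to a magnetostatic equilibrium, while by (\ref{E1.3}) it has to keep its topology. Syrovatskii \cite{Syr}, Parker \cite{Parker} and Moffatt \cite{Moffatt} argued that these two requirements are in general incompatible with smoothness, so that current sheets must form. A variational form of the question, for planar potentials with a saddle point, is discussed in \cite[Chapter III]{AK}. In three dimensions, Enciso and Peralta-Salas \cite{EP} found locally generic fields that are not topologically equivalent to any equilibrium. Their obstruction uses the absence of first integrals, and so has no planar analogue. Beekie, Friedlander and Vicol \cite{BFV} gave an example of infinite-time growth for Moffatt's relaxation equation in three dimensions. The aim of this paper is to prove that the current of (\ref{E1.1}) does become unbounded, for open sets of smooth data and for generic data.

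We measure the current on sets of bounded area. Put
$$
\|j\|_*=\sup\{\|j\|_{L^2(A)}:\ A\subset\Omega,\ |A|\leq1\},
$$
so that $\|j\|_*\leq\|j\|_{L^q(\Omega)}$ for all $2\leq q\leq\infty$. We say that $(v_0,b_0)$ \emph{generates a current singularity} if either it has no global strong solution, or its global strong solution satisfies
\begin{equation}
\lim_{t\to\infty}\int_t^{t+1}\|j(s)\|_*^2\,ds=\infty.\label{E1.4}
\end{equation}
A \emph{hill} of $\phi$ at level $h$ is a bounded connected component of $\{\phi>h\}$. A \emph{basin} is a hill of $-\phi$. Hills and basins are the magnetic islands of the two polarities.

\begin{thm}\label{T1}
Let $\Omega=\R^2$, $\bar b\neq0$ and $(v_0,b_0)\in D^2$. Assume that $\phi_0$ has a hill and no basin, or a basin and no hill. Then $(v_0,b_0)$ generates a current singularity. Moreover, there is $c>0$, depending only on the data, such that
\begin{equation}
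\sup_{0\leq t\leq T}\|b(t)-\bar b\|_{H^2}\geq c\,T^{1/68}\qquad\textrm{for all }1\leq T<T^*.\label{E1.5}
\end{equation}
\end{thm}

\begin{thm}\label{T2}
Let $\bar b=0$. Assume that $\varphi\in C_c^\infty(\R^2)$ is nonnegative, has no basin, and has a nondegenerate saddle point which is the only critical point on its level. If $\Omega=\R^2$, let $\phi_0=\varphi$. If $\Omega=\T^2$, assume that $\varphi$ is supported in $(0,1)^2$, and let $\phi_0$ be its periodic extension. Then $(v_0,b_0)$ generates a current singularity for every divergence-free $v_0\in H^2$.
\end{thm}

\begin{thm}\label{T3}
(i) Let $\Omega=\T^2$, or let $\Omega=\R^2$ and $\bar b\neq0$. Let $\mathcal N$ be the closed set of data in $D^2$ for which $b_0$ vanishes at some point. Then the data that generate a current singularity contain a dense $G_\delta$ subset of $\mathcal N$.

(ii) Let $\Omega=\R^2$, $\bar b=0$, and let $m\geq2$ be an integer. Then the data that generate a current singularity contain a dense $G_\delta$ subset of $D^m$.
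\end{thm}

\begin{rem}
Suppose that all critical points of $\phi_0$ are nondegenerate, that one is a local maximum, and that none is a local minimum. For $m\geq3$ this is an open condition in $D^m$, and it implies the hypothesis of Theorem \ref{T1}. An example with $\bar b=(1,0)^\top$ is
$$
\phi_0=x_2+\lambda e^{-|x|^2},\qquad\lambda>\sqrt{e/2}.
$$
Thus the uniform $H^2$ bound of \cite{Zhang} is false without the smallness assumption. For the rescaled potential $r\phi_0(x/r)$ we have $\|b_0-\bar b\|_{H^s}\to0$ as $r\to0$, for every $s<1$. Hence even a smooth perturbation with arbitrarily small energy can generate a current singularity.
\end{rem}

\begin{rem}\label{R2}
Let $\omega(s)=e^{-1/(1-s^2)}$ for $|s|<1$, and $\omega(s)=0$ otherwise. The function
\begin{equation}
\varphi_*(x)=(1+2x_1^2)\,\omega(x_1)\,\omega(x_2)\label{E1.6}
\end{equation}
has two maxima and one saddle in $(-1,1)^2$, and no other critical point there. It satisfies the hypothesis of Theorem \ref{T2}, after a change of scale if $\Omega=\T^2$. So do its positive multiples. Hence the rest state is unstable in every $H^m$, $m\geq2$, on both domains. If $\Omega=\T^2$ and $\bar b=0$, then $\mathcal N=D^2$ in Theorem \ref{T3}.
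\end{rem}

\begin{rem}
If (\ref{E1.4}) fails, the field accumulates at an equilibrium of class $H^1_{\loc}$. Three observations exclude this.
\begin{description}
\item[(1)] A hill in a uniform field forces a fixed amount of return current to flow outside the hills (Lemma \ref{L3.1}). An equilibrium with no basin carries no current there (Lemma \ref{L3.2}).
\item[(2)] A nonnegative equilibrium potential in $H^2(\R^2)$ with no basin has circular level curves (Lemma \ref{L4.1}). Two discs cannot fill a third one.
\item[(3)] A closed curve of null points isolates the field inside it. This turns (2) into a local obstruction, which can be inserted near any null point at an arbitrarily small cost in $H^2$.
\end{description}
Equilibria are steady Euler flows, and (1) and (2) belong to the rigidity theory of such flows; see \cite{HN,GPSY,Ruiz,WZ}. Lemma \ref{L4.1} is a variant of the local symmetry theorem of Brock \cite{Brock}, whose continuous Steiner symmetrization was applied to Euler flows in \cite{GPSY,WZ}. We give a direct proof at $H^2$ regularity, using the pairing of intervals against a radial kernel from \cite{CHVY}. The way (\ref{E1.5}) is deduced from a lower bound on the force follows Kiselev and Yao \cite{KY}.
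\end{rem}

\begin{rem}
We do not decide whether the singularity occurs in finite or in infinite time, and we do not describe its shape. The exponent in (\ref{E1.5}) has not been optimized. Theorem \ref{T3}(i) is stated in $H^2$, the space of \cite{Zhang,DPZ}, and its proof uses that $H^2$ does not embed in $C^1$. We do not know whether it holds in $D^m$ for $m\geq3$.
\end{rem}

\textbf{Notation.} We write $1_A$ for the indicator function of $A$, $(\cdot|\cdot)$ for the $L^2$ inner product, and $\mathbb P$ for the Leray projector. The letter $Q$ denotes a unit square, and $B_R$ a disc of radius $R$. On $\T^2$ we assume that $v$ has zero mean, as we may by Galilean invariance.

\section{Level curves and limiting equilibria}\label{S2}
By a \emph{potential} we mean a function $\phi\in H^2_{\loc}(\R^2)$, taken continuous. Its field and current are denoted by $b$ and $j$. We use three known facts.
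\begin{description}
\item[(F1)] (\cite{BKK}; see also \cite[Theorem 2.1]{KPR}.) Almost every $h\in\R$ is a \emph{regular level}, in the following sense. The set $\{\phi=h\}$ is a closed one-dimensional $C^1$ submanifold of $\R^2$, and $\phi$ is differentiable with nonzero gradient at each of its points. Its components, which we call \emph{level curves}, are Jordan curves or unbounded curves.
\item[(F2)] (Coarea formula, \cite{MSZ}.) For Borel $g\geq0$, $\int g|b|\,dx=\int_\R\int_{\{\phi=h\}}g\,ds\,dh$.
\item[(F3)] If $g\in W^{1,1}_{\loc}$, then $\nabla g=0$ a.e. on $\{g=0\}$. In particular, $j=0$ a.e. on $\{b=0\}$.
\end{description}

A continuous function has no basin if and only if its minimum over $\overline U$ is attained on $\partial U$ for every bounded open set $U$. This property is preserved under homeomorphisms of $\R^2$ and under locally uniform limits.

\begin{lem}\label{L2.1}
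Let $\phi$ be a potential with no basin, and let $\gamma$ be a bounded level curve at a regular level $h$. Then the interior of $\gamma$ is a component of $\{\phi>h\}$, and $\gamma$ is contained in a hill.
\end{lem}
\begin{proof}
Inside $\gamma$ we have $\phi\geq h$. The inequality is strict, because there is no local minimum at a regular level. A thin outer collar of $\gamma$ does not meet $\{\phi=h\}$. Since $\nabla\phi\neq0$ on $\gamma$, we have $\phi<h$ on this collar. Hence $\phi\leq h'<h$ on some Jordan curve surrounding $\gamma$, and the component of $\{\phi>h'\}$ containing $\gamma$ is bounded.
\end{proof}

\begin{lem}\label{L2.2}
Let $\phi$ be a potential, and let $g\in L^2_{\loc}$ satisfy $\dv(gb)=0$. Then, for a.e. $h$, the function $g$ is constant a.e. on each level curve at level $h$.
\end{lem}
\begin{proof}
Let $\beta\in C_c^\infty(\R)$ and $\theta\in C^1_c(\R^2)$. Since $gb\in L^{4/3}_{\loc}$ and $\beta(\phi)\theta\in W^{1,4}$, we can test the equation with $\beta(\phi)\theta$. Using $b\cdot\nabla\phi=0$ and (F2), we get
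$$
0=\int g\,\beta(\phi)\,b\cdot\nabla\theta\,dx=\int_\R\beta(h)\int_{\{\phi=h\}}g\,\partial_s\theta\,ds\,dh,
$$
where the curves are oriented by $b$. Let $\theta$ run through a countable set that is dense in $C^1_c(B_k)$ for each $k$. Then, for a.e. $h$, the inner integral vanishes for all $\theta$. Thus $\partial_sg=0$ on each curve.
\end{proof}

For any potential we have
\begin{equation}
\dv(b\otimes b)=\tfrac12\nabla|b|^2+j\nabla\phi,\qquad \mathrm{curl}\,\dv(b\otimes b)=\dv(jb).\label{E2.1}
\end{equation}
We call $\phi$ an \emph{equilibrium} if the last expression vanishes. By Lemma \ref{L2.2}, the current of an equilibrium is constant on each level curve of a.e. level.

The next lemma is stated for a sequence of solutions, as Theorem \ref{T3} requires.

\begin{lem}\label{L2.3}
Let $(v^n,b^n)$ be global strong solutions with the same $\bar b$, uniformly bounded energies, and flows $X^n_t$. Let $y_0\in\R^2$ be such that $\phi_0^n(y_0)$ is bounded. Assume that, for some $M$ and all $n$,
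\begin{equation}
\liminf_{t\to\infty}\int_t^{t+1}\|j^n\|_*^2\,ds\leq M.\label{E2.2}
\end{equation}
Then there are times $s_n$ such that the maps $Y_n=X^n_{s_n}-X^n_{s_n}(y_0)$ and the potentials $\phi_n=\phi_0^n\circ Y_n^{-1}$ have the following properties along a subsequence.
\begin{description}
\item[(a)] The $\phi_n$ have a common modulus of continuity on $\R^2$. For every bounded open set $U$, the norms $\|j_n\|_{L^2(Y_n(U))}$ are bounded.
\item[(b)] The $\phi_n$ converge, locally uniformly and weakly in $H^2_{\loc}$, to an equilibrium $\phi$ with $\sup_Q\|b\|_{H^1(Q)}<\infty$. If $\Omega=\R^2$, then $b-\bar b\in L^2(\R^2)$.
\end{description}
\end{lem}
\begin{proof}
By (\ref{E1.2}) and (\ref{E2.2}), there are unit intervals $I_n$ such that
$$
\int_{I_n}\|j^n\|_*^2\,dt\leq M+1,\qquad\int_{I_n}\|\nabla v^n\|_{L^2}^2\,dt\leq\frac1n.
$$
Choose $s_n\in I_n$ with $\|j^n(s_n)\|_*^2\leq M+1$. The interior estimate for the div-curl system and the energy bound give
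\begin{equation}
\sup_Q\|b^n(t)\|_{H^1(Q)}\leq C(1+\|j^n(t)\|_*).\label{E2.3}
\end{equation}
By (\ref{E1.3}), $\phi_n$ is a translate of $\phi^n(s_n)$. So (\ref{E2.3}) gives the common modulus of continuity. It also gives a subsequence that converges as in (b), with $b_n\to b$ strongly in $L^2_{\loc}$. The limit inherits the bounds on $b$.

If $\Omega=\R^2$, the bound for $j_n$ in (a) follows from $|Y_n(U)|=|U|$. If $\Omega=\T^2$, then $Y_n$ commutes with integer translations, so $Y_n(U)$ covers the torus with the same bounded multiplicity as $U$. The bound follows again.

It remains to show that $\phi$ is an equilibrium. Let $(\tilde v^n,\tilde b^n)$ be the solution on $I_n$, shifted to the time interval $[0,1]$ and translated in space in the same way as $\phi_n$. Since $\|v\|_{L^4}^2\leq C\|v\|_{L^2}\|\nabla v\|_{L^2}$, we have $\tilde v^n\to0$ in $L^2([0,1];L^2_{\loc})$. The induction equation then shows that $\tilde b^n(t)-b_n\to0$ weakly in $L^2_{\loc}$, uniformly in $t$. By (\ref{E2.3}), $\tilde b^n$ is bounded in $L^2([0,1];H^1_{\loc})$. Rellich's theorem now gives $\tilde b^n\to b$ in $L^2([0,1];L^2_{\loc})$. Passing to the limit in the curl of the momentum equation, we obtain $\mathrm{curl}\,\dv(b\otimes b)=0$.
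\end{proof}

\section{Estimates for the return current}\label{S3}
In this section $\bar b\neq0$, and $\phi$ is a potential with $\|b-\bar b\|_{L^2(\R^2)}\leq E$. We denote by $W$ the union of all hills of $\phi$, and put $\xi=(-\bar b_2,\bar b_1)^\top$. Then $|\nabla\phi-\xi|=|b-\bar b|$. The first lemma uses no equation.

\begin{lem}\label{L3.1}
Assume that $|W\cap Q|\geq a>0$ for some unit square $Q$. Then there are $c_0,R>0$, depending only on $E$, $a$ and $|\bar b|$, such that
\begin{equation}
\int_{B_R\setminus W}|j|\,dx\geq c_0,\label{E3.1}
\end{equation}
where $B_R$ is concentric with $Q$.
\end{lem}
\begin{proof}
Let $V$ be a hill at level $h$. Then $w=(\phi-h)1_V$ belongs to $H^1$, has compact support, and satisfies $\nabla w=1_V\nabla\phi$. Hence $\int_Vb\,dx=0$, and
\begin{equation}
\int_V|b|^2dx+|V||\bar b|^2=\int_V|b-\bar b|^2dx.\label{E3.2}
\end{equation}
Let $\zeta\in H^1\cap L^\infty$ be nonnegative with compact support. Test $-\Delta\phi=j$ with $\zeta\min(w/\epsilon,1)$. The term in which the derivative falls on the second factor is nonnegative. Letting $\epsilon\to0$, we obtain
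\begin{equation}
\int_V\nabla\phi\cdot\nabla\zeta\,dx\leq\int_Vj\zeta\,dx.\label{E3.3}
\end{equation}

Any two hills are nested or disjoint. So $W$ is the increasing union of a sequence of sets, each a finite disjoint union of hills. It follows that (\ref{E3.2}) and (\ref{E3.3}) hold with $W$ in place of $V$. It also follows that $1_W\nabla\phi$ is a limit of gradients in $L^2_{\loc}$. Therefore there is $z\in H^1_{\loc}$ with
$$
1_{W^c}\nabla\phi=\xi+\nabla z,\qquad\int_Qz\,dx=0.
$$
We have $\nabla z=-\xi$ on $W$, and $\|\nabla z\|_{L^2}\leq E$ by (\ref{E3.2}). Subtracting (\ref{E3.3}) for $W$ from the identity $\int\nabla\phi\cdot\nabla\zeta=\int j\zeta$, we get
\begin{equation}
\int_{W^c}j\zeta\,dx\leq\int\nabla z\cdot\nabla\zeta\,dx.\label{E3.4}
\end{equation}

By Poincar\'e's inequality, $\|z\|_{L^2(Q)}\leq E$. So $z^2\leq2E^2/a$ on a subset of $W\cap Q$ of area at least $a/2$. Hence
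$$
\int_Q\frac{|\nabla z|^2}{1+z^2}\,dx\geq c_1:=\frac{a|\bar b|^2}{2(1+2E^2/a)}.
$$
For $R$ large, there is a logarithmic cutoff $\chi$ supported in $B_R$, with $0\leq\chi\leq1$, $\chi=1$ on $Q$, and $\pi E\|\nabla\chi\|_{L^2}\leq c_1/2$. Taking $\zeta=\chi\,(\frac\pi2-\arctan z)$ in (\ref{E3.4}), we find
$$
\int_{W^c}j\zeta\,dx\leq-\int\chi\frac{|\nabla z|^2}{1+z^2}\,dx+\pi E\|\nabla\chi\|_{L^2}\leq-\frac{c_1}2.
$$
Since $0\leq\zeta\leq\pi$, this proves (\ref{E3.1}).
\end{proof}

If $\phi$ has no basin, then by Lemma \ref{L2.1} every point outside $W$ at a regular level lies on an unbounded level curve. We use the Bernoulli function to show that such curves carry little current. Assume that $\sup_Q\|b\|_{H^1(Q)}<\infty$. Summing the inequality
\begin{equation}
\|g\|_{L^4(Q)}^4\leq C\|g\|_{L^2(Q)}^2\|g\|_{H^1(Q)}^2\label{E3.5}
\end{equation}
over a grid of squares, we see that $b-\bar b\in L^4$. Hence $\Sigma=b\otimes b-\bar b\otimes\bar b\in L^2$. Define
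$$
f=\mathbb P\,\dv\Sigma,\qquad p=\Delta^{-1}\dv\dv\Sigma-\tfrac12\mathrm{tr}\,\Sigma\in L^2.
$$
Then $f$ is the solenoidal part of the Lorentz force, and (\ref{E2.1}) gives
\begin{equation}
j\nabla\phi=\nabla p+f.\label{E3.6}
\end{equation}

\begin{lem}\label{L3.2}
If $\phi$ is an equilibrium with $\sup_Q\|b\|_{H^1(Q)}<\infty$ and with no basin, then $\phi$ has no hill.
\end{lem}
\begin{proof}
Here $f=0$, so $p\in W^{1,4/3}_{\loc}$ and $\dv(pb)=b\cdot\nabla p=0$. By Lemma \ref{L2.2}, $p$ is constant on each level curve of a.e. level. By (F2), we also have for a.e. $h$
$$
\int_{\{\phi=h\}}\frac{p^2+|b-\bar b|^2}{|b|}\,ds<\infty.
$$
Suppose that $p$ is a nonzero constant on a level curve $\gamma$ at such a level. Then $\int_\gamma|b|^{-1}ds<\infty$. Since $|b|^2\leq2|b-\bar b|^2+2|\bar b|^2$, we also get $\int_\gamma|b|\,ds<\infty$. So $\gamma$ has finite length, by the Cauchy--Schwarz inequality.

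Thus $p=0$ on the unbounded level curves of a.e. level. By (F2), $p=0$ a.e. on $\{b\neq0\}\setminus W$. By (F3) and (\ref{E3.6}), $j=0$ a.e. outside $W$. Lemma \ref{L3.1} now shows that the open set $W$ is empty.
\end{proof}

The following quantitative version will give (\ref{E1.5}).

\begin{lem}\label{L3.3}
Assume that $\phi$ has no basin, that $|W\cap Q|\geq a>0$ for some $Q$, and that $\|b-\bar b\|_{H^2}\leq\Lambda$ with $\Lambda\geq1$. Then
\begin{equation}
\|f\|_{L^2}\geq c\Lambda^{-16},\label{E3.7}
\end{equation}
where $c>0$ depends only on $E$, $a$ and $|\bar b|$.
\end{lem}
\begin{proof}
Put $\epsilon=\|f\|_{L^2}$, and let $B_R$ be the disc from Lemma \ref{L3.1}. Since $H^2$ is an algebra, we have
\begin{equation}
\|b\|_{L^\infty}\leq C\Lambda,\qquad\|p\|_{H^2}+\|f\|_{H^1}\leq C\Lambda^2.\label{E3.8}
\end{equation}
We use the following inequality three times. For $g\in H^2(B_{2R})$ and a Borel set $A\subset\R$,
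\begin{equation}
\int_{B_R\cap\{g\in A\}}|\nabla g|^2dx\leq C|A|\,\|\nabla g\|_{H^1(B_{2R})}.\label{E3.9}
\end{equation}
To prove it, multiply $\Delta g$ by $\chi\beta(g)$ and integrate by parts. Here $\beta(s)=|A\cap(-\infty,s)|$, and $\chi\geq0$ is a cutoff supported in $B_{2R}$ and equal to $1$ on $B_R$.

By (\ref{E3.6}), $|b\cdot\nabla p|\leq|b||f|$. Also, $p$ is continuous and tends to zero at infinity. Hence, for a.e. $h$, on every unbounded level curve at level $h$,
$$
p^2\leq m(h):=2\int_{\{\phi=h\}}|p||f|\,ds.
$$
(To justify this, approximate $p$ in $H^2$ by functions in $C_c^\infty$, and use (F2) to pass to the limit on a.e. level.) By (F2) and (\ref{E3.8}), $\int m\,dh\leq C\Lambda^3\epsilon$. So for $\lambda>0$ the set $A=\{m>\lambda^2\}$ satisfies $|A|\leq C\Lambda^3\epsilon\lambda^{-2}$.

For $\delta>0$, the set $B_R\setminus W$ is therefore covered, up to a null set, by the following three subsets of $B_R$:
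$$
A_1=\{|b|\leq\delta\},\qquad A_2=\{|b|>\delta,\ |p|\leq\lambda\},\qquad A_3=\{|b|>\delta,\ \phi\in A\}.
$$
We apply (\ref{E3.9}) to the components of $b$, to $p$, and to $\phi$, respectively. Using (\ref{E3.6}) on $A_2$, we get
$$
\int_{A_1}j^2dx\leq C\delta\Lambda,\qquad\delta^2\int_{A_2}j^2dx\leq C(\lambda\Lambda^2+\epsilon^2),\qquad\delta^2|A_3|\leq C\Lambda|A|.
$$
Since $\|j\|_{L^2}\leq C\Lambda$, Lemma \ref{L3.1} and the Cauchy--Schwarz inequality give
$$
c_0^2\leq C\left(\delta\Lambda+\frac{\lambda\Lambda^2+\epsilon^2}{\delta^2}+\frac{\Lambda^6\epsilon}{\delta^2\lambda^2}\right).
$$
Take $\delta=\kappa\Lambda^{-1}$ and $\lambda=\kappa^3\Lambda^{-4}$. The right-hand side becomes $C(2\kappa+\kappa^{-2}\Lambda^2\epsilon^2+\kappa^{-8}\Lambda^{16}\epsilon)$. Fixing $\kappa$ small, we obtain (\ref{E3.7}).
\end{proof}

\section{Rigidity of isolated clusters}\label{S4}
We begin with the symmetry lemma. It does not assume that the current is a single-valued function of the potential, and it makes no assumption on the sign of the current.

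\begin{lem}\label{L4.1}
Let $\psi\in H^2(\R^2)$ be nonnegative with no basin. Assume that, for a.e. $h>0$, the function $\Delta\psi$ is constant a.e. on each level curve at level $h$. Then every hill of $\psi$ at a positive level is an open disc.
\end{lem}
\begin{proof}
The function $\psi$ tends to zero at infinity. By Lemma \ref{L2.1}, for regular $h>0$ the set $\{\psi>h\}$ is the union of the interiors of finitely many disjoint $C^1$ Jordan curves, none of which lies inside another.

\emph{Step 1. A functional on horizontal chords.} A \emph{chord} is a triple $I=(x_2,h,(l,r))$, where $h>0$ and $(l,r)$ is a component of $\{x_1:\psi(x_1,x_2)>h\}$. Let $\mu$ be the measure on chords given by $dx_2\,dh$ times the counting measure. Write $x^-=(l,x_2)$ and $x^+=(r,x_2)$ for the endpoints. For a.e. $x_2$, the function $\psi(\cdot,x_2)$ is $C^1$. The layer-cake formula and the one-dimensional area formula then give, for Borel $g\geq0$,
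\begin{equation}
\int g\psi\,dx=\int\!\!\int_l^rg\,dx_1\,d\mu,\qquad\int g|\partial_1\psi|\,dx=\int[g(x^-)+g(x^+)]\,d\mu.\label{E4.1}
\end{equation}
For $\mu$-a.e. chord, $\psi$ is differentiable at $x^\pm$, and $\partial_1\psi(x^-)>0>\partial_1\psi(x^+)$.

Put $w(I)=\arctan\frac{l+r}2$, and define
$$
\mathcal L(g)=\int w(I)\,[g(x^-)-g(x^+)]\,d\mu(I).
$$
By (\ref{E4.1}), $\mathcal L$ is a bounded linear functional on $L^2(\R^2)$. Clearly $\mathcal L(\psi)=0$. The two endpoints of a.e. chord lie on the same level curve, so $\mathcal L(\Delta\psi)=0$ as well.

Let $k$ be the standard Gaussian density on $\R$. Put $k_\epsilon=\epsilon^{-1}k(\cdot/\epsilon)$ and $G_\epsilon(x)=k_\epsilon(x_1)k_\epsilon(x_2)$. Since $\epsilon^{-2}(G_\epsilon*\psi-\psi)\to\frac12\Delta\psi$ in $L^2$, we conclude that
\begin{equation}
\epsilon^{-2}\mathcal L(G_\epsilon*\psi)\to0\qquad\textrm{as }\epsilon\to0.\label{E4.2}
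\end{equation}

\emph{Step 2. Positivity.} Let $K(s)=\int_0^sk$, which is odd and strictly increasing. For two chords $I$ and $I'$, put
$$
S_\epsilon(I,I')=K\Big(\frac{l-l'}\epsilon\Big)+K\Big(\frac{r-r'}\epsilon\Big)-K\Big(\frac{l-r'}\epsilon\Big)-K\Big(\frac{r-l'}\epsilon\Big).
$$
By the first formula in (\ref{E4.1}),
$$
G_\epsilon*\psi(x^-)-G_\epsilon*\psi(x^+)=\int k_\epsilon(x_2-x_2')S_\epsilon(I,I')\,d\mu(I').
$$
The integral of the absolute value is at most $G_\epsilon*\psi(x^-)+G_\epsilon*\psi(x^+)$, which is $\mu$-integrable. Since $S_\epsilon$ is antisymmetric, Fubini's theorem gives
\begin{equation}
\mathcal L(G_\epsilon*\psi)=\frac12\iint[w(I)-w(I')]\,k_\epsilon(x_2-x_2')\,S_\epsilon(I,I')\,d\mu(I')\,d\mu(I).\label{E4.3}
\end{equation}
Let $d$ be the center of $(l,r)$ minus the center of $(l',r')$, and let $\rho,\rho'$ be the half-lengths. Then
$$
S_\epsilon=\Theta(|\rho-\rho'|)-\Theta(\rho+\rho'),\qquad\Theta(\sigma)=K\Big(\frac{d-\sigma}\epsilon\Big)+K\Big(\frac{d+\sigma}\epsilon\Big).
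$$
For $d\geq0$, the function $\Theta$ is nonincreasing on $[0,\infty)$. So $S_\epsilon$ has the sign of $d$, and the integrand in (\ref{E4.3}) is nonnegative.

\emph{Step 3. Reflection of the normals.} Fix a chord $I$ with the differentiability properties of Step 1, and fix $(\eta,\tau)\in\R^2$. For small $\epsilon$, let $I'$ be the chord over $(x_2+\epsilon\eta,h+\epsilon\tau)$ whose interval contains $\frac{l+r}2$. The function $\psi$ is differentiable at $x^\pm$, and it is continuous and larger than $h$ between these points. Hence
$$
l'=l+\epsilon\alpha^-+o(\epsilon),\qquad r'=r+\epsilon\alpha^++o(\epsilon),\qquad\alpha^\pm=\frac{\tau-\eta\,\partial_2\psi(x^\pm)}{\partial_1\psi(x^\pm)}.
$$
Therefore $S_\epsilon(I,I')\to-K(\alpha^-)-K(\alpha^+)$, and
$$
\frac{w(I)-w(I')}\epsilon\to-\frac12w_1(I)(\alpha^-+\alpha^+),\qquad w_1(I)=\frac1{1+(l+r)^2/4}.
$$
In (\ref{E4.3}) we keep only these pairs of chords, and we change variables from $(x_2',h')$ to $(\eta,\tau)$. By Fatou's lemma and (\ref{E4.2}),
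$$
\int w_1(I)\iint(\alpha^-+\alpha^+)\,[K(\alpha^-)+K(\alpha^+)]\,k(\eta)\,d\eta\,d\tau\,d\mu(I)=0.
$$
The integrand is positive unless $\alpha^-+\alpha^+=0$. Hence, for $\mu$-a.e. chord,
\begin{equation}
\partial_1\psi(x^+)=-\partial_1\psi(x^-),\qquad\partial_2\psi(x^+)=\partial_2\psi(x^-).\label{E4.4}
\end{equation}

\emph{Step 4. Conclusion.} The hypotheses are invariant under rotations, so we can apply (\ref{E4.4}) in a countable dense set of directions. Fix a regular level $h>0$ outside the exceptional null sets, and a level curve $\gamma$ at this level. Call a segment $[y,z]$ \emph{admissible} if its endpoints lie on $\gamma$, it is transversal to $\gamma$ at both of them, and its other points lie inside $\gamma$. Such a segment persists, with continuously varying endpoints, under small perturbations of its line. By (\ref{E4.4}) and continuity, every admissible segment has the following property: the normal lines of $\gamma$ at $y$ and at $z$ are mirror images in the perpendicular bisector of $[y,z]$.

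Let $x\in\gamma$. Apply Sard's theorem to the $C^1$ function $y\mapsto\arg(y-x)$ on $\gamma\setminus\{x\}$. It shows that there is an admissible segment $[y,x]$. Then $[y,z]$ is admissible for all $z\in\gamma$ near $x$. Let $n$ be the inward normal at $y$, and put
$$
F(z)=\frac{|z-y|^2}{(z-y)\cdot n}.
$$
The gradient of $F$ is parallel to $n-2(n\cdot e)e$, where $e=(z-y)/|z-y|$. This vector is the mirror image of $n$, so it is normal to $\gamma$ at $z$. Thus $F$ is constant along $\gamma$ near $x$, that is, $\gamma$ is a circular arc near $x$. Since $x$ is arbitrary, $\gamma$ is a circle.

So the hills at a.e. positive level are discs. Any hill at a positive level is a bounded increasing union of such hills, and is therefore a disc too.
\end{proof}

We say that a continuous function $\phi_0$ on $\R^2$ has a \emph{locked cluster} if there are open sets $U_0\subset U_1$, with $U_0$ bounded, such that the following holds after a constant is added to $\phi_0$.
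\begin{description}
\item[(C1)] We have $\phi_0\geq0$ in $U_1$ and $\phi_0=0$ on $\partial U_0$. Either $U_1=\R^2$, or $U_1$ is bounded and $\min_{\partial U_1}\phi_0>\max_{\overline U_0}\phi_0$.
\item[(C2)] The function $\psi_0=\phi_01_{U_0}$ has no basin.
\item[(C3)] The function $\psi_0$ has hills $V,V_1,V_2$ at positive levels, such that $V_1$ and $V_2$ are disjoint subsets of $V$ and
$$
\sqrt{|V_1|}+\sqrt{|V_2|}>\sqrt{|V|}.
$$
\end{description}

\begin{lem}\label{L4.2}
Let $\phi_0$ have a locked cluster. Let $(v^n,b^n)$ be global strong solutions with the same $\bar b$ and uniformly bounded energies. Assume that $\delta_n=\sup_{U_1}|\phi_0^n-\phi_0|\to0$. Then
$$
\lim_{n\to\infty}\ \liminf_{t\to\infty}\int_t^{t+1}\|j^n\|_*^2\,ds=\infty.
$$
\end{lem}
\begin{proof}
Otherwise (\ref{E2.2}) holds along a subsequence. Apply Lemma \ref{L2.3} with $y_0\in V$, and let $Y_n$, $\phi_n$ and $\phi$ be as there.

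Let $G$ be one of the sets $U_0,V,V_1,V_2$, and let $h_G$ be the value of $\phi_0$ on $\partial G$. Put
$$
g_G=(\phi_0-h_G)1_G,\qquad g_{G,n}=g_G\circ Y_n^{-1}.
$$
A segment that leaves $Y_n(G)$ meets $Y_n(\partial G)$. So the oscillation of $g_{G,n}$ on any segment is at most that of $\phi_n$ plus $2\delta_n$. By Lemma \ref{L2.3}(a) and the Arzel\`a--Ascoli argument, a subsequence of $g_{G,n}$ converges locally uniformly to a continuous function $g_{G,\infty}\geq0$. We write $G_\infty=\{g_{G,\infty}>0\}$ and $\psi=g_{U_0,\infty}$.

\emph{Step 1. The function $\psi$ satisfies the hypotheses of Lemma \ref{L4.1}.} By (C2), $\psi$ has no basin. Let $U=\{\psi>0\}$. Each compact subset of $U$ lies in $Y_n(U_0)$ for large $n$. Hence $|U|\leq|U_0|$, $\psi=\phi1_U$, and $\phi=0$ on $\partial U$. By Lemma \ref{L2.3}(a), also $j1_U\in L^2$.

By (C1) and the common modulus of continuity, there is $r>0$ such that, for large $n$, the $r$-neighborhood of $Y_n(U_0)$ lies in $Y_n(U_1)$. On the latter set $\phi_n\geq-\delta_n$. So $\phi\geq0$ in a neighborhood of $\overline U$, and every point of $\partial U$ is a local minimum of $\phi$.

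On a.e. line parallel to the $x_i$-axis, $\phi$ is $C^1$ with a locally absolutely continuous derivative. This derivative vanishes at the points of $\partial U$. It follows that $\partial_i^2\psi=1_U\partial_i^2\phi$ for $i=1,2$, so $\Delta\psi=-j1_U\in L^2$. Since $\psi$ is bounded and $|U|<\infty$, we get $\psi\in H^2(\R^2)$.

The level curves of $\psi$ at a positive level are level curves of the equilibrium $\phi$. By Lemma \ref{L2.2}, $\Delta\psi$ is constant on each of them, for a.e. level.

\emph{Step 2. For $G=V,V_1,V_2$, the set $G_\infty$ is a disc of area $|G|$.} We have $\psi_0>h_V>0$ on $V$. So there is $r'>0$ such that, for large $n$, the $r'$-neighborhood of $Y_n(V)$ lies in $Y_n(U_0)$. This neighborhood has area at most $|U_0|$. Since $Y_n(V)$ is connected and contains the origin, the sets $Y_n(V)$ stay in a fixed disc. Thus $g_{G,n}\to g_{G,\infty}$ uniformly on $\R^2$. The maps $Y_n$ preserve area, so $|G_\infty|=|G|$.

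Next, $G_\infty$ is connected. Indeed, let $x,x'\in G_\infty$. For some $\epsilon>0$ and all large $n$, both points lie in $Y_n(\{g_G\geq\epsilon\})$. The compact set $\{g_G\geq\epsilon\}$ is contained in a compact connected set $\Gamma\subset G$, and $\min_\Gamma g_G>0$. By uniform convergence, the connected set $Y_n(\Gamma)$ lies in $G_\infty$ for large $n$.

On $G_\infty$ we have $\psi=h_G+g_{G,\infty}$. Hence $\psi>h_G$ in $G_\infty$, and $\psi=h_G$ on its boundary. So $G_\infty$ is a hill of $\psi$, and it is a disc by Lemma \ref{L4.1}.

Finally, $g_{V_1}g_{V_2}=0$ and $g_{V_i}\leq g_V$. These relations pass to the limit. Thus a disc of area $|V|$ contains two disjoint discs of areas $|V_1|$ and $|V_2|$. The sum of the two smaller radii is at most the larger radius, which contradicts (C3).
\end{proof}

\section{Proofs of Theorems \ref{T1}--\ref{T3}}\label{S5}

\noindent\textbf{Proof of Theorem \ref{T1}.}
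Replacing $b$ by $-b$ if necessary, we assume that $\phi_0$ has no basin and has a hill $V_0$, at level $h$.

Suppose that the solution is global and that (\ref{E1.4}) fails. Apply Lemma \ref{L2.3} to the constant sequence, with $y_0\in V_0$. The limiting equilibrium $\phi$ is uniformly continuous, has no basin, and satisfies $\phi(0)>h$. Let $D$ be the component of $\{\phi>h\}$ containing the origin. Every compact connected subset of $D$ that contains the origin lies in $Y_n(V_0)$ for large $n$. So $|D|\leq|V_0|$. By uniform continuity, $D\cap\{\phi>h'\}$ is then bounded for $h<h'<\phi(0)$. Thus $\phi$ has a hill, which contradicts Lemma \ref{L3.2}.

We now prove (\ref{E1.5}). The constants below depend only on the data. At each time, $\phi(t)$ has no basin and has the hill $V_t=X_t(V_0)$. The $L^q$ norms of $w=(\phi(t)-h)1_{V_t}$ do not depend on $t$. By (\ref{E3.2}) and (\ref{E1.2}), $\|\nabla w\|_{L^2}\leq C$. Summing (\ref{E3.5}) over a grid, we get
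$$
0<\|w\|_{L^4}^4\leq C\sup_Q\|w\|_{L^2(Q)}^2\leq C\sup_Q|V_t\cap Q|.
$$
So Lemma \ref{L3.3} applies at every time, with the same $E$ and $a$. Put $\Lambda=1+\sup_{t\leq T}\|b(t)-\bar b\|_{H^2}$. Then
\begin{equation}
\int_0^T\|f\|_{L^2}^2\,dt\geq cT\Lambda^{-32}.\label{E5.1}
\end{equation}

On the other hand, the momentum equation reads $f=\partial_tv+\mathbb P\,\dv(v\otimes v)-\Delta v$. Taking its inner product with $f=\mathbb P\,\dv\Sigma$, we obtain
$$
\|f\|_{L^2}^2=\frac d{dt}(v|f)+(\nabla v|\partial_t\Sigma)+(\nabla v-v\otimes v|\nabla f).
$$
By (\ref{E1.2}), $\|v\|_{L^4}^2\leq C\|\nabla v\|_{L^2}$. The induction equation gives
$$
\|\partial_t\Sigma\|_{L^2}\leq C\|b\|_{L^\infty}\big(\|b\|_{L^\infty}\|\nabla v\|_{L^2}+\|v\|_{L^4}\|\nabla b\|_{L^4}\big)\leq C\Lambda^2(1+\|\nabla v\|_{L^2}).
$$
Combining these bounds with (\ref{E3.8}) and (\ref{E1.2}), we get for $T\geq1$
\begin{equation}
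\int_0^T\|f\|_{L^2}^2\,dt\leq C\Lambda^2\Big(1+\int_0^T\big(\|\nabla v\|_{L^2}+\|\nabla v\|_{L^2}^2\big)dt\Big)\leq C\Lambda^2T^{1/2}.\label{E5.2}
\end{equation}
From (\ref{E5.1}) and (\ref{E5.2}), $\Lambda^{34}\geq cT^{1/2}$. Since $b_0\neq\bar b$, this implies (\ref{E1.5}).
{\hfill$\square$\medskip}

\noindent\textbf{Proof of Theorem \ref{T2}.}
We show that $\phi_0$ has a locked cluster, with $U_0=\{\varphi>0\}$ and $U_1=\R^2$. The theorem then follows from Lemma \ref{L4.2}, applied to a constant sequence. Conditions (C1) and (C2) are clear, with $\psi_0=\varphi$.

Let $x_*$ be the saddle, let $h_*=\varphi(x_*)>0$, and let $\Gamma$ be the component of $\{\varphi\geq h_*\}$ containing $x_*$. All other points at level $h_*$ are noncritical. Hence every component of $\Gamma\cap\{\varphi>h_*\}$ contains one of the two sectors at $x_*$ in which $\varphi>h_*$.

These two sectors lie in different components $V_1$ and $V_2$. Otherwise some Jordan curve through $x_*$, contained in $\{\varphi\geq h_*\}$, would enclose a sector in which $\varphi<h_*$. Then $\varphi$ would have a basin. Since the level set has zero area, $|\Gamma|=|V_1|+|V_2|$.

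As $h\uparrow h_*$, the hill $V$ at level $h$ that contains $\Gamma$ decreases to $\Gamma$. Therefore
$$
|V|\to|V_1|+|V_2|<\big(\sqrt{|V_1|}+\sqrt{|V_2|}\big)^2,
$$
and (C3) holds for $h$ close to $h_*$.
{\hfill$\square$\medskip}

\noindent\textbf{Proof of Theorem \ref{T3}.}
Let $\mathcal X$ be the complete metric space $\mathcal N$ in case (i), and $D^m$ in case (ii). For $M\in\mathbb N$, let $\mathcal G_M\subset\mathcal X$ be the set of data that either have no global strong solution, or have one with
$$
\liminf_{t\to\infty}\int_t^{t+1}\|j\|_*^2\,ds>M.
$$
Convergence of data in $D^2$ implies locally uniform convergence of suitably normalized potentials. So by Lemma \ref{L4.2}, a datum that has a locked cluster with $U_1$ bounded is an interior point of every $\mathcal G_M$. Every datum in $\bigcap_M\mathcal G_M$ generates a current singularity. By Baire's theorem, it remains to show that the data with such a cluster are dense in $\mathcal X$.

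Let $\varphi_*$ be as in (\ref{E1.6}). Choose $\rho\in C_c^\infty((2,4))$ with $\rho\geq0$ and $\rho(3)>\max\varphi_*$, and put $\varphi_\sharp(x)=\varphi_*(x)+\rho(|x|)$. By the proof of Theorem \ref{T2}, $\varphi_\sharp$ has a locked cluster with $U_0=(-1,1)^2$ and $U_1=\{|x|<3\}$.

Suppose that $\phi_0$ is constant on some small disc. Add to it $\delta\varphi_\sharp((x-x_0)/r)$, with $x_0$ and $r$ fixed so that the support lies in this disc. (On $\T^2$, all modifications are extended periodically.) The new potential has a locked cluster, and its field has null points. As $\delta\to0$, the new datum converges to the old one. So it suffices to show that the data whose potential is constant on some disc are dense in $\mathcal X$.

In case (ii) this holds because the fields with potential in $C_c^\infty(\R^2)$ are dense among the divergence-free fields in $H^m$.

In case (i), let $b_0$ vanish at a point, which we take to be the origin. We mollify $\phi_0$, and then subtract a small linear function multiplied by a fixed cutoff. In this way we reduce to the case where $\phi_0$ is smooth and $\nabla\phi_0(0)=0$. Then $g=\phi_0-\phi_0(0)=O(|x|^2)$. Let $\chi_\epsilon$ be a logarithmic cutoff with $\chi_\epsilon=1$ for $|x|\leq\epsilon^2$, $\chi_\epsilon=0$ for $|x|\geq\epsilon$, and
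$$
|\nabla^k\chi_\epsilon|\leq\frac C{|x|^k|\log\epsilon|},\qquad k=1,2,3.
$$
Then
$$
\|\chi_\epsilon g\|_{H^3}\leq C\epsilon+\frac C{|\log\epsilon|}\Big(\int_{\epsilon^2}^\epsilon\frac{dr}r\Big)^{1/2}\to0\qquad\textrm{as }\epsilon\to0.
$$
The potential $\phi_0-\chi_\epsilon g$ is constant near the origin, and its field converges to $b_0$ in $H^2$. This proves the density, and hence Theorem \ref{T3}.
{\hfill$\square$\medskip}

\end{document}
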